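\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{\mathbf H}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ba}{\backslash}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
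\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}

\title[Isospectrality and representation equivalence]
{Isospectrality and representation equivalence for locally symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J53, 22E40, 11F72, 11U09.}
\keywords{Isospectral, representation equivalent, Sunada's theorem, $\tau$-spectrum}

\begin{document}

\begin{abstract}
Let $G/K$ be an irreducible symmetric space of non-compact type.
We prove a converse to Sunada's theorem for its closed arithmetic quotients, in every rank: the Laplace spectrum of $\Gamma\backslash G/K$ determines, for each $N$, the distribution modulo $N$ of the characteristic polynomials of the elements of $\Gamma$, up to a finite group of symmetries.
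No transcendence conjecture is used.

For congruence subgroups of a division algebra of degree $n\geq3$ over $\mathbb Q$, we deduce that isospectrality on functions forces the multiplicities in $L^2(\Gamma\backslash G)$ to agree outside a set of density zero.
Under a condition on the levels they agree everywhere.
The exceptional set cannot be removed in general: we construct two closed quotients of $\operatorname{SL}_3(\mathbb R)/\operatorname{SO}(3)$ that are $\tau$-isospectral for every $K$-type $\tau$, and $\tau$-representation equivalent for none.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X=G/K$ be an irreducible symmetric space of non-compact type, of dimension $d$.
Here $G$ is the group of real points of a simply connected, almost $\R$-simple algebraic group, and $K$ is a maximal compact subgroup.
By a \emph{lattice} we mean a discrete cocompact subgroup $\Gamma$ of $G$ that acts freely on $X$ modulo the center, so that $\Gamma\ba X$ is a closed manifold.
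Each $\tau\in\widehat K$ defines a homogeneous vector bundle on $X$, and the Casimir element induces an elliptic operator $\Delta_{\tau,\Gamma}$ on its $\Gamma$-invariant sections.
For trivial $\tau$ this is the Laplace--Beltrami operator.
If $n_\Gamma(\pi)$ is the multiplicity of $\pi\in\widehat G$ in $L^2(\Gamma\ba G)$, $\lambda(\pi)$ is its Casimir eigenvalue and $[\tau:\pi]=\dim\Hom_K(\tau,\pi)$, then
\begin{equation}\label{eq:mult}
\mult_{\Delta_{\tau,\Gamma}}(\lambda)=\sum_{\pi\in\widehat G:\ \lambda(\pi)=\lambda}n_\Gamma(\pi)\,[\tau:\pi].
\end{equation}

Two quotients are \emph{$\tau$-isospectral} if these multiplicities agree, and \emph{isospectral} if this holds for trivial $\tau$.
Two lattices are \emph{representation equivalent} if they have the same $n_\Gamma(\pi)$ for all $\pi$, and \emph{$\tau$-representation equivalent} if this holds whenever $[\tau:\pi]\neq0$.
By \eqref{eq:mult}, representation equivalence gives $\tau$-isospectrality for all $\tau$.
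This is the mechanism behind the constructions of Vign\'eras \cite{Vi80}, Sunada \cite{Su85} and DeTurck and Gordon \cite{DG89}.
In Sunada's construction it comes from two almost conjugate subgroups of a finite group.
One would like to go in the other direction.
\begin{quote}
If $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are isospectral, are $\Gamma_1$ and $\Gamma_2$ almost conjugate in a suitable sense? Are they representation equivalent?
\end{quote}

Most of what is known concerns rank one.
There Pesce \cite{Pe96} showed that isospectrality gives $\tau$-representation equivalence for trivial $\tau$.
Lauret and Miatello \cite{LM21} call the corresponding implication for a general $\tau$ the \emph{representation-spectral converse}, and prove it for infinitely many $\tau$ on each compact symmetric space of rank one.
Isospectrality gives full representation equivalence for hyperbolic $2$-orbifolds \cite{DR11}, but Bartel and Page \cite{BP24} found that it does not for hyperbolic $3$-orbifolds.
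Katz and McReynolds \cite{KM26} recently proved a converse to Vign\'eras's construction for principal congruence surfaces.
Rajan \cite{Ra10} has put forward the general expectation that the spectrum of a congruence manifold determines its arithmetic.

In higher rank there are many isospectral pairs \cite{Sp89,Mc14}, but the converse meets two obstacles.
The eigenvalue $\lambda(\pi)$ is a single function of several parameters of $\pi$.
Dually, the squared length of a closed geodesic is a sum of squares of logarithms of algebraic numbers, and coincidences among such sums are not understood.
For this reason the higher rank results of Prasad and Rapinchuk \cite{PR09} assume Schanuel's conjecture.
Other work starts from the multiplicities $n_\Gamma(\pi)$ or from infinitesimal characters \cite{BR11,BPR14,BMS24}, or compares Laplace spectra only with each other \cite{PS26}.

In this article we start from the Laplace spectrum on functions and prove unconditional converses.
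Let $c:G\to\C^r$ be the vector of fundamental characters of the complexification of $G$.
For $G=\SL_n(\R)$ its entries are, up to sign, the coefficients of the characteristic polynomial.
The center of the complexification and the automorphisms of the Dynkin diagram generate a finite group $\mathcal A$ acting linearly on $\C^r$.
We call the orbit $\mathcal A\,c(\gamma)$ the \emph{type} of $\gamma$.
Suppose $\Gamma$ is arithmetic, which by Margulis's theorem is automatic in rank at least two.
Then $c(\Gamma)$ consists of integers of a number field, and $c$ modulo $N$ factors through a finite quotient of $\Gamma$.
So the proportion of elements of $\Gamma$ with a given type modulo $N$ is well defined.

\begin{theorem}\label{thm:main}
Let $\Gamma_1,\Gamma_2$ be arithmetic lattices in $G$ such that $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are isospectral.
\begin{enumerate}
\item[(i)] For every $N\geq1$, the types of the elements of $\Gamma_1$ and of $\Gamma_2$ have the same distribution modulo $N$.
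\item[(ii)] Suppose $G$ is neither a complex group nor of type $D_{2m}$.
Let $\HH$ be a simply connected group over a totally real field $F$, equal to $G$ at one real place and compact at the others.
Suppose $\Gamma_i=\HH(F)\cap U_i$, where $U_i\subset\HH(\A_{F,f})$ is a compact open subgroup containing the center of $\HH(F)$.
Then $U_1$ and $U_2$ are \emph{stably almost conjugate}: their Haar probability measures have the same image in $\mathfrak c(\A_{F,f})$, where $\mathfrak c=\HH/\!\!/\HH$ is the variety of semisimple conjugacy classes.
\end{enumerate}
\end{theorem}

Thus every isospectral pair satisfies Sunada's condition, with conjugacy replaced by equality of characteristic polynomials.
For division algebras the two notions are close enough to control the multiplicities.

\begin{theorem}\label{thm:division}
Let $D$ be a central division algebra of degree $n\geq3$ over $\Q$, let $\HH=\SL_1(D)$ and $G=\HH(\R)$.
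Let $\Gamma_i=\HH(\Q)\cap U_i$ be lattices as in Theorem~\ref{thm:main}(ii), with $\Gamma_1\ba X$ and $\Gamma_2\ba X$ isospectral.
\begin{enumerate}
\item[(i)] For every sufficiently large finite set of primes $S$ and every irreducible smooth representation $\Pi$ of $D_S^\times=\prod_{p\in S}D_p^\times$, one has $\dim\Pi^{U_{1,S}}=\dim\Pi^{U_{2,S}}$.
\item[(ii)] One has $n_{\Gamma_1}(\pi)=n_{\Gamma_2}(\pi)$, unless $\pi$ occurs in an automorphic representation of $D_\A^\times$ that is isomorphic to its twist by a non-trivial Dirichlet character.
Moreover, for every $\tau\in\widehat K$,
\begin{equation}\label{eq:density}
\sum_{\lambda(\pi)\leq\lambda}|n_{\Gamma_1}(\pi)-n_{\Gamma_2}(\pi)|\,[\tau:\pi]=o(\lambda^{d/2})\qquad(\lambda\to\infty).
\end{equation}
\item[(iii)] Suppose that, for $i=1,2$, every element of $\widehat\Z^\times$ is the reduced norm of an element of $D_{\A_f}^\times$ normalizing $U_i$.
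Then $\Gamma_1$ and $\Gamma_2$ are representation equivalent.
\end{enumerate}
\end{theorem}

Since $\lambda^{d/2}$ is the order of growth in Weyl's law, \eqref{eq:density} says that the spectrum on functions determines almost all of $L^2(\Gamma\ba G)$.
The hypothesis in (iii) holds for the groups of type $\Gamma(N)$, $\Gamma_0(N)$ and $\Gamma_1(N)$, and for all groups of level $N$ when $n$ is prime to $N\varphi(N)$.
Our last result shows that some such hypothesis is needed, and that Pesce's theorem already fails in rank two.

\begin{theorem}\label{thm:example}
There are congruence lattices $\Gamma_1,\Gamma_2$ in $\SL_3(\R)$, coming from one division algebra over $\Q$, with the following property.
For every $\tau\in\widehat{\SO(3)}$, the closed $5$-manifolds $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are $\tau$-isospectral, but $\Gamma_1$ and $\Gamma_2$ are not $\tau$-representation equivalent.
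\end{theorem}

The method of \cite{LM21} is to show that almost every eigenvalue is \emph{tame}, that is, comes from essentially one representation.
We carry out the same plan on the geometric side of the trace formula, and show that almost every length comes from one type.
The theorem of Pila and Wilkie, used together with Ax's theorem as in \cite{PZ08}, shows that accidental coincidences of lengths are very rare.
Property (T) then shows that they carry a negligible part of the heat trace.
The use of generic elements is due to Prasad and Rapinchuk \cite{PR09}.
The role of self-twists goes back to Labesse and Langlands \cite{LL79}, and was brought to isospectral problems by Rajan \cite{Ra07} and by Bartel and Page \cite{BP24}.

Section~\ref{sec:prelim} collects facts on arithmetic lattices and on the heat trace.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:converse} and applied to division algebras in Section~\ref{sec:division}.
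Section~\ref{sec:example}, which is independent of the others, contains the proof of Theorem~\ref{thm:example}.

\section{Preliminaries}\label{sec:prelim}

We identify the complexification of $G$ with $\GG(\C)$, where $\GG$ is a simply connected Chevalley group over $\Z$.
Let $T$ be its split maximal torus, with character group $\PP$, root system $\Phi$ and Weyl group $W$, and let $Z\subset T(\C)$ be the center.
The root system is irreducible unless $G$ is a complex group, in which case it has two isomorphic components.
The map $c$ separates the $W$-orbits in $T(\C)$.

Every element $\gamma$ of a lattice is semisimple, and we choose $s=s_\gamma\in T(\C)$ conjugate to it.
Since $\gamma$ lies in a maximal torus defined over $\R$, there is an involution $\theta=\theta_\gamma\in\Aut(\Phi)$ such that
\begin{equation}\label{eq:theta}
\overline{\psi(s)}=(\theta\psi)(s)\qquad\text{for all }\psi\in\PP.
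\end{equation}
If $\Phi$ has two components, $\theta$ interchanges them.
We give $X$ the metric of the Killing form.
Then the length $\ell(\gamma)=\min_x\dist(x,\gamma x)$ satisfies
\begin{equation}\label{eq:length}
\ell(\gamma)^2=\sum_{\alpha\in\Phi}(\log|\alpha(s)|)^2
\end{equation}
(see \cite[\S8]{PR09}).
In particular it depends only on the type of $\gamma$.

Let $\Gamma$ be an arithmetic lattice.
Every sufficiently large Galois number field $E\subset\C$ has the following properties.
\begin{enumerate}
\item[(A1)] After conjugation in $\GG(\C)$, one has $\Gamma\subset\GG(\OO_E[1/N_0])$ for some $N_0$, and $\Gamma$ preserves an $\OO_E$-lattice in each fundamental representation.
Hence $c(\Gamma)\subset\OO_E^r$, and $c$ modulo $N$ factors through a finite quotient of $\Gamma$.
\item[(A2)] Let $p_1,\dots,p_k$ be distinct large primes that split completely in $E$, and choose a prime of $E$ over each.
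Then the reduction map $\Gamma\to\prod_j\GG(\F_{p_j})$ is onto.
\item[(A3)] For fixed $\psi\in\PP$, the algebraic number $\psi(s_\gamma)$ has degree at most $|W|[E:\Q]$ and logarithmic height $O(1+\ell(\gamma))$.
\end{enumerate}
Property (A2) is strong approximation \cite[Thm.~7.12]{PlR}.
The height bound in (A3) holds because, by cocompactness, $\gamma$ is conjugate to a word of length $O(1+\ell(\gamma))$ in fixed generators.

Let $p_t(x,y)$ be the heat kernel of $X$.
As $X$ has non-positive curvature,
\begin{equation}\label{eq:gauss}
0<p_t(x,y)\leq(4\pi t)^{-d/2}e^{-\dist(x,y)^2/4t}
\end{equation}
(see \cite[Ch.~VIII]{Ch}).
For a lattice $\Gamma$ with bounded fundamental domain $\mathcal F\subset X$, define a measure on $\Gamma$ by
\[
\mu_t(\gamma)=\mu_t^\Gamma(\gamma)=\frac1{|\Gamma\cap Z|}\int_{\mathcal F}p_t(x,\gamma x)\,dx.
\]
Its total mass is the heat trace of $\Gamma\ba X$.
It is invariant under inversion and under multiplication by $\Gamma\cap Z$.

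\begin{lemma}\label{lem:lengths}
If $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are isospectral, then for all $\ell\geq0$ and $t>0$,
\[
\mu_t^{\Gamma_1}\{\gamma:\ell(\gamma)=\ell\}=\mu_t^{\Gamma_2}\{\gamma:\ell(\gamma)=\ell\}.
\]
\end{lemma}

\begin{proof}
We use Bismut's formula for orbital integrals \cite[Thm.~6.1.1]{Bi}.
It shows that a conjugacy class of length $\ell$ has mass
\[
e^{\beta t}\,e^{-\ell^2/4t}\,t^{-m/2}\int_{\R^q}J(Y)\,e^{-|Y|^2/4t}\,dY .
\]
Here $\beta$ depends only on $X$, the integers $m,q\geq0$ depend on the class, and $J$ is an explicit real analytic function of at most exponential growth.
There are finitely many classes of bounded length.
By inserting Gaussian integrals in extra variables, we may take $q\geq1$ and the same $m$ for all classes of length $\ell$ in both groups.
In polar coordinates, the difference of the two masses in the statement becomes
\[
e^{\beta t}\,e^{-\ell^2/4t}\,t^{-m/2}\int_0^\infty g(u)\,e^{-u^2/4t}\,du
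\]
with $g$ real analytic on $\R$.

Suppose $\ell$ is the least length for which this difference is not identically zero, and let $\ell_+$ be the next length in $\Gamma_1\cup\Gamma_2$.
The total masses agree.
So by \eqref{eq:gauss} and the exponential bound on the growth of orbits, the difference is $O(t^{-d/2}e^{-\ell_+^2/4t})$ as $t\to0$.
By Watson's lemma all Taylor coefficients of $g$ at $0$ vanish.
Hence $g=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:equi}
There is a constant $C=C(\Gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$, and let $\lambda_1$ be the first positive eigenvalue of $\Gamma'\ba X$.
For $t\geq1$, every coset of $\Gamma'$ has $\mu_t$-mass within $Ce^{-\lambda_1(t-1)}$ of $[\Gamma:\Gamma']^{-1}$.
\item[(ii)] $\mu_t\{\gamma:\ell(\gamma)>Ct\}\to0$ as $t\to\infty$.
\end{enumerate}
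\end{lemma}

\begin{proof}
Let $p'_t$ be the heat kernel of $\Gamma'\ba X$.
The coset $\Gamma'\gamma$ has mass
\[
\frac{|\Gamma'\cap Z|}{|\Gamma\cap Z|}\int_{\mathcal F}p'_t(x,\gamma x)\,dx.
\]
The constant eigenfunction contributes $[\Gamma:\Gamma']^{-1}$.
By Cauchy--Schwarz, the other eigenfunctions contribute at most $e^{-\lambda_1(t-1)}\max_xp'_1(x,x)$ to the integrand.
This maximum is at most the corresponding one for $\Gamma\ba X$, which proves (i).

If $\ell(\gamma)>Ct$ and $t\geq 1$, then \eqref{eq:gauss} gives $p_t(x,\gamma x)\leq e^{-C\dist(x,\gamma x)/4}$.
So (ii) holds once $C/4$ exceeds the exponential growth rate of the orbits.
\end{proof}

\section{The converse to Sunada's theorem}\label{sec:converse}

In this section $\Gamma_1,\Gamma_2$ are arithmetic lattices in $G$.
We fix a field $E$ satisfying (A1)--(A3) for both and containing the values of characters on $Z$.
We write $\mu_t$ for either of the two measures.

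\begin{definition}
A number $\ell\geq0$ is \emph{tame} if all elements of $\Gamma_1\cup\Gamma_2$ of length $\ell$ have the same type.
\end{definition}

Our goal is to show that the elements of tame length carry almost all the mass of $\mu_t$ for large $t$.
Let $E'$ be obtained from $E$ by adjoining all roots of unity of degree at most $|W|^2[E:\Q]$ over $\Q$.
For $\gamma\in\Gamma_1\cup\Gamma_2$ we have $c(\gamma)\in E^r$, so each $\sigma\in\Gal(\Qb/E)$ satisfies $\sigma s_\gamma=w_\sigma s_\gamma$ for some $w_\sigma\in W$.
We call $\gamma$ \emph{generic} if $s_\gamma$ has trivial stabilizer in $W$ and $\sigma\mapsto w_\sigma$ maps $\Gal(\Qb/E')$ onto $W$.

Put $V=\PP\otimes\Q$.
For $s\in T(\Qb)$, let $j_s:V\to\Qb^\times\otimes\Q$ be the linear map induced by $\psi\mapsto\psi(s)$.

\begin{lemma}\label{lem:generic}
If $\gamma$ is generic, then $j_{s_\gamma}$ is injective.
The $\mu_t$-mass of the non-generic elements tends to $0$ as $t\to\infty$.
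\end{lemma}

\begin{proof}
The kernel of $j_{s_\gamma}$ is stable under $W$, by genericity, and under $\theta$, by \eqref{eq:theta}.
So it is $0$ or $V$.
In the second case $\gamma$ has finite order, hence is central, and so is not generic.

The second assertion follows from a standard sieve argument (cf.\ \cite{JKZ13}).
Fix $w\in W$.
The regular semisimple elements of $\GG(\F_p)$ whose centralizer is a torus of type $w$ make up a proportion at least $1/(2|W|)$, for $p$ large.
Suppose $p$ splits completely in $E'$ and $\gamma$ reduces to such an element.
Then $s_\gamma$ has trivial stabilizer, and $w_\sigma$ is conjugate to $w$ for a Frobenius element $\sigma\in\Gal(\Qb/E')$.
By (A2) and Lemma~\ref{lem:equi}(i), the mass of the $\gamma$ for which this fails at $k$ given primes tends to a limit that is at most $(1-1/(2|W|))^k$.
Now let $k\to\infty$, and recall that no proper subgroup of $W$ meets every conjugacy class.
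\end{proof}

The next result sharpens the isogeny theorem of \cite[\S4]{PR09} for elements of equal length.

\begin{proposition}\label{prop:rigid}
Let $\gamma,\gamma'\in\Gamma_1\cup\Gamma_2$, with $\gamma$ generic and $\ell(\gamma)=\ell(\gamma')$.
Suppose $\psi(s_\gamma)=\psi'(s_{\gamma'})$ for some $\psi,\psi'\in\PP$ with $\theta_\gamma\psi=\psi\neq0$.
Then $\gamma$ and $\gamma'$ have the same type.
\end{proposition}

\begin{proof}
Write $s=s_\gamma$ and $s'=s_{\gamma'}$.
The element $\psi$ has a non-zero part in each irreducible component of $V$, so it generates $V$ as a $\Q[W]$-module.
Hence $j_s(\psi)$ generates $j_s(V)$ under $\Gal(\Qb/E')$.
The space $j_{s'}(V)$ is Galois stable and contains $j_s(\psi)$, so it contains $j_s(V)$.
Since $j_s$ is injective, the two spaces are equal and $j_{s'}$ is injective.
Thus $j_s=j_{s'}\circ\phi$ for some $\phi\in\GL(V)$.
Comparing the Galois actions shows that $\phi$ normalizes $W$.

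It follows that $\phi$ permutes the components of $V$.
It is a similarity on each of them, because they are absolutely irreducible.
By \eqref{eq:theta} and \eqref{eq:length}, the linear forms $\log|j_s|$ and $\log|j_{s'}|$ have one and the same non-zero norm on every component.
They correspond under $\phi$, so $\phi$ is an isometry.

For $\alpha\in\Phi$, conjugation by $\phi$ takes the reflection in $\alpha$ to a reflection in $W$.
So $\phi\alpha=q\beta$ with $\beta\in\Phi$ and $q\in\Q$.
Then $q^2=|\alpha|^2/|\beta|^2\in\{1,2^{\pm1},3^{\pm1}\}$, which forces $q=\pm1$.
Therefore $\phi\in\Aut(\Phi)$.
Replacing $s'$ by its transform under $\phi$ does not change its type, and we may now assume $j_s=j_{s'}$.

Then $z=s's^{-1}$ has finite order.
Its coordinates are roots of unity in the field $E(s,s')$, which has degree at most $|W|^2[E:\Q]$, so they lie in $E'$.
Each $\sigma\in\Gal(\Qb/E')$ acts on $s$ and on $s'$ through the same $w_\sigma$, because $j_s=j_{s'}$ is injective.
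Hence $z=\sigma z=w_\sigma z$, and $z$ is fixed by $W$.
This means that $\alpha^\vee(\alpha(z))=1$ for every root $\alpha$.
The coroots are injective since $\GG$ is simply connected, so $z\in Z$.
\end{proof}

It remains to produce a multiplicative relation from an equality of lengths.
For $Y\subset\R^m$, let $Y^{\rm alg}$ be the union of the connected semialgebraic subsets of $Y$ of positive dimension.
We use Pila's extension of the Pila--Wilkie theorem \cite{PW06} to algebraic points.
It applies to the real exponential field, which is o-minimal by \cite{Wi96}.

\begin{theorem}[{\cite[Thm.~1.6]{Pi09}}]\label{thm:pila}
Let $Y\subset\R^m$ be definable in the real exponential field, let $e\geq1$ and let $\epsilon>0$.
The number of points of $Y\smallsetminus Y^{\rm alg}$ whose coordinates are algebraic of degree at most $e$ and of multiplicative height at most $H$ is $O(H^\epsilon)$.
\end{theorem}

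\begin{lemma}\label{lem:ax}
Let $Q,Q'$ be positive definite rational quadratic forms on $\R^k,\R^{k'}$, and let
\[
Y=\{(x,y)\in\R_{>0}^k\times\R_{>0}^{k'}:Q(\log x)=Q'(\log y)\}.
\]
If $(x,y)\in Y^{\rm alg}$, then $\prod_i x_i^{a_i}=\prod_jy_j^{b_j}$ for some $a\in\Z^k\smallsetminus\{0\}$ and $b\in\Z^{k'}$.
\end{lemma}

\begin{proof}
There is an injective continuous semialgebraic path $(x(u),y(u))$ in $Y$, defined for $0\leq u<1$, that starts at $(x,y)$ and is analytic for $u>0$.
Its coordinates generate, modulo constants, a free abelian group of rank $m\geq1$.
Choose a basis $f_1,\dots,f_m$ of positive algebraic functions.
Then
\[
\log x(u)=\xi+A\log f(u),\qquad\log y(u)=\xi'+A'\log f(u),
\]
where $\xi,\xi'$ are constant vectors and the integer matrices $A,A'$ have no common kernel.

The functions $\log f_j$ are linearly independent over $\Q$ modulo constants.
By Ax's theorem \cite{Ax71}, the field $\C(\log f,f)$ has transcendence degree at least $m+1$.
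As $\C(f)$ has transcendence degree one, the $\log f_j$ are algebraically independent.
Hence
\[
Q(\xi+Az)=Q'(\xi'+A'z)\qquad\text{for all }z\in\R^m.
\]
Let $v,v'$ be the first columns of $A,A'$.
The quadratic terms give $Q(v)=Q'(v')$, so $v\neq0$.
Differentiating in $z_1$ gives $Q(v,\log x(u))=Q'(v',\log y(u))$ for the associated bilinear forms.
Let $u\to0$ and clear denominators.
\end{proof}

\begin{proposition}\label{prop:tame}
The $\mu_t$-mass of the elements whose length is not tame tends to $0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:equi}(ii) and~\ref{lem:generic}, it suffices to consider generic $\gamma$ with $\ell(\gamma)\leq Ct$.
If $\ell(\gamma)$ is not tame, there is $\gamma'\in\Gamma_1\cup\Gamma_2$ of the same length and of a different type.

Suppose $G$ has real rank one.
Then the length determines the spectral radius of $\operatorname{Ad}\gamma$, whose square is $(\alpha+\theta_\gamma\alpha)(s_\gamma)$ for some root $\alpha$.
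So Proposition~\ref{prop:rigid} shows that there is no such $\gamma'$.

Suppose now that the rank is at least two.
For each involution $\theta\in\Aut(\Phi)$ fix a basis $\psi_1,\dots,\psi_k$ of $(1+\theta)\PP$.
Attach to $\gamma$ the point $x=(\psi_i(s_\gamma))_i\in\R_{>0}^k$, where $\theta=\theta_\gamma$.
By \eqref{eq:theta} and \eqref{eq:length}, $\ell(\gamma)^2=Q_\theta(\log x)$ for a positive definite rational form $Q_\theta$.
Attach $\theta'$ and $y$ to $\gamma'$ in the same way.
Then $(x,y)$ lies in the set $Y$ defined by $Q_\theta$ and $Q_{\theta'}$.
It does not lie in $Y^{\rm alg}$, by Lemma~\ref{lem:ax} and Proposition~\ref{prop:rigid}.
By (A3) and Theorem~\ref{thm:pila}, there are $O(e^{\epsilon t})$ possibilities for $(\theta,x)$, for every $\epsilon>0$.
Generic elements with the same $(\theta,x)$ have the same type, again by Proposition~\ref{prop:rigid}.
So the elements $\gamma$ under consideration lie in $O(e^{\epsilon t})$ fibres of $c$.

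It remains to show that each fibre has mass $O(e^{-\delta t})$ for a fixed $\delta>0$.
Since $G$ has property (T), there is $\lambda_0>0$ such that $\lambda_1(\Gamma'\ba X)\geq\lambda_0$ for all lattices $\Gamma'$.
Put $\delta=\lambda_0/(1+\dim G)$.
For large $t$, choose a prime $p\in[e^{\delta t},2e^{\delta t}]$ that splits completely in $E$.
By the Lang--Weil estimate, a fibre of $c$ contains a proportion $O(1/p)$ of $\GG(\F_p)$.
By (A2) and Lemma~\ref{lem:equi}(i), a fibre of $c$ in $\Gamma_i$ therefore has mass
\[
O\bigl(p^{-1}+p^{\dim G}e^{-\lambda_0t}\bigr)=O(e^{-\delta t}).\qedhere
\]
\end{proof}

Write $\mu_t^{\Gamma_i}(\mathfrak t)$ for the mass of the elements of type $\mathfrak t$.

\begin{theorem}\label{thm:tv}
If $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are isospectral, then
\[
\sum_{\mathfrak t}\bigl|\mu_t^{\Gamma_1}(\mathfrak t)-\mu_t^{\Gamma_2}(\mathfrak t)\bigr|\longrightarrow0\qquad(t\to\infty).
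\]
\end{theorem}

\begin{proof}
The types of tame length contribute zero, by Lemma~\ref{lem:lengths}.
The others are covered by Proposition~\ref{prop:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The elements of $\Gamma_i$ with a given type modulo $N$ form a union of cosets of a normal subgroup of finite index.
By Lemma~\ref{lem:equi}(i), their mass tends to their proportion.
So (i) follows from Theorem~\ref{thm:tv}.

In the situation of (ii), a non-trivial diagram automorphism acts by $c(\gamma)\mapsto c(\gamma^{-1})$.
Let $\gamma$ be generic and let $\gamma'\in\HH(F)$ have the same type.
Then $c(\gamma')=c(z\gamma^{\pm1})$ with $z\in Z$.
The element $z$ is determined by this equation and the sign.
Indeed, if $z's_\gamma=ws_\gamma$ with $z'\in Z$, then $w=1$ by the injectivity of $j_{s_\gamma}$, and so $z'=1$.
Since $\gamma$ and $\gamma'$ are $F$-rational, uniqueness shows that $z$ lies in the center of $\HH(F)$.

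Thus the values of $c$ on the elements of $\HH(F)$ of this type form a single orbit under inversion and multiplication by the center of $\HH(F)$.
These operations preserve $\Gamma_i$ and $\mu_t^{\Gamma_i}$.
Together with Lemma~\ref{lem:generic}, this shows that Theorem~\ref{thm:tv} remains true with the fibres of $\HH(F)\to\mathfrak c(F)$ in place of types.

Finally, let $f$ be a locally constant function on $\mathfrak c(\A_{F,f})$.
Its pullback to $U_i$ factors through a finite quotient, onto which $\Gamma_i$ maps by strong approximation.
By Lemma~\ref{lem:equi}(i), its $\mu_t^{\Gamma_i}$-integral tends to its Haar integral over $U_i$.
So the two Haar integrals are equal.
\end{proof}

\section{Quotients defined by division algebras}\label{sec:division}

We keep the notation of Theorem~\ref{thm:division}.
Thus $G$ is $\SL_n(\R)$ or $\SL_{n/2}(\mathbb H)$, and $c$ is given by the reduced characteristic polynomial.
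Fix a maximal order $\OO$ of $D$.
Let $S$ be a finite set of primes, containing the ramified ones, such that $U_i=U_{i,S}\times\prod_{p\notin S}\OO_p^1$ for $i=1,2$.

\begin{proof}[Proof of Theorem~\ref{thm:division}(i)]
The restriction of $\Pi$ to $\HH(\Q_S)$ is admissible of finite length.
Its character $\Theta$ is a locally integrable function \cite{HC}, invariant under conjugation by $D_S^\times$.
Regular semisimple elements with the same reduced characteristic polynomial are conjugate in $D_S^\times$.
So $\Theta$ is a function of $c$ outside a null set.
The dimension of $\Pi^{U_{i,S}}$ is the integral of $\Theta$ against the Haar probability measure of $U_{i,S}$.
By Theorem~\ref{thm:main}(ii), it does not depend on $i$.
\end{proof}

Choose a torsion-free compact open subgroup $Z_0$ of the center of $D_S^\times$, and put
\[
\widetilde U_i=U_{i,S}Z_0\times\prod_{p\notin S}\OO_p^\times,\qquad
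\mathcal Y_i=D^\times\ba D_\A^\times/\R_{>0}\widetilde U_i.
\]
The group $\widetilde U_i$ is compact and open, and it meets $\HH(\A_f)$ in $U_i$.
The finite group $\mathcal C=\widehat\Z^\times/\nrd\widetilde U_i$ does not depend on $i$, and the reduced norm maps $\mathcal Y_i$ onto $\mathcal C$.
By strong approximation and the Hasse--Schilling norm theorem, the fibres are the $G$-orbits.
The fibre through $g\in D_{\A_f}^\times$ is $\Gamma_i^g\ba G$, where $\Gamma_i^g=\HH(\Q)\cap gU_ig^{-1}$.

We have $L^2(\mathcal Y_i)=\bigoplus_\Pi\mathcal H_i(\Pi)$, where $\Pi$ runs through the automorphic representations of $D_\A^\times/\R_{>0}$.
Here $\mathcal H_i(\Pi)$ is $\Pi_\infty\otimes\Pi_f^{\widetilde U_i}$, repeated according to the multiplicity of $\Pi$.
Part (i) gives
\begin{equation}\label{eq:iso}
\mathcal H_1(\Pi)\simeq\mathcal H_2(\Pi)\quad\text{as $G$-modules, for every }\Pi.
\end{equation}

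\begin{proof}[Proof of Theorem~\ref{thm:division}(iii)]
By hypothesis, every fibre of $\mathcal Y_i\to\mathcal C$ passes through an element $g$ that normalizes $U_i$.
So $L^2(\mathcal Y_i)$ is the sum of $|\mathcal C|$ copies of $L^2(\Gamma_i\ba G)$.
Now apply \eqref{eq:iso}.
\end{proof}

For part (ii) we need a consequence of the equidistribution of Hecke eigenvalues (cf.\ \cite{Sa87}).
For $p\notin S$, let $T_p$ be the Hecke operator of $\operatorname{diag}(p,1,\dots,1)$ on $L^2(\mathcal Y_i)$.
It commutes with $G$.

\begin{lemma}\label{lem:hecke}
For each $\tau$, the number of eigenvalues at most $\lambda$ of $\Delta_\tau$ on the kernel of $T_p$ is $o(\lambda^{d/2})$.
\end{lemma}

\begin{proof}
We may assume that the center of $\HH(\Q)$ acts trivially on $\tau$, since otherwise there are no sections.
Put $B=T_p^*T_p$, and regard $B^k$ also as a function on $\GL_n(\Q_p)$.
On each fibre of $\mathcal Y_i$, the trace of $B^ke^{-t\Delta_\tau}$ is a sum over a discrete set of elements $\gamma\in\HH(\Q)$ of integrals of the heat kernel at $(x,\gamma x)$.
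A non-central $\gamma$ fixes a null set in $X$.
So, by the Gaussian bound for the heat kernel and dominated convergence, these elements contribute $o(t^{-d/2})$ as $t\to0$.
Hence
\[
\frac{\tr(B^ke^{-t\Delta_\tau})}{\tr(e^{-t\Delta_\tau})}\longrightarrow B^k(1)\qquad(t\to0).
\]

By Macdonald's Plancherel formula \cite{Ma71}, the numbers $B^k(1)$ are the moments of $p^{n-1}|z_1+\dots+z_n|^2$ for an absolutely continuous probability measure on the torus $|z_j|=1$.
This distribution has no atom at $0$.
Since $B$ is bounded, convergence of moments gives weak convergence.
So the trace of $e^{-t\Delta_\tau}$ on $\ker B$ is $o(t^{-d/2})$.
Take $t=1/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:division}(ii)]
A character $\chi\in\widehat{\mathcal C}$ acts on $L^2(\mathcal Y_i)$ by multiplication by $\chi\circ\nrd$.
This commutes with $G$ and maps $\mathcal H_i(\Pi)$ onto $\mathcal H_i(\Pi\otimes\chi)$.
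The space fixed by $\widehat{\mathcal C}$ is $L^2(\Gamma_i\ba G)$.
An orbit of $\widehat{\mathcal C}$ through a representation $\Pi$ with trivial stabilizer contributes to this space a $G$-module isomorphic to $\mathcal H_i(\Pi)$.
By \eqref{eq:iso}, this contribution does not depend on $i$.
Therefore $|n_{\Gamma_1}(\pi)-n_{\Gamma_2}(\pi)|$ is at most the multiplicity of $\pi$ in the sum of the spaces $\mathcal H_1(\Pi)$ for which $\Pi\simeq\Pi\otimes\chi$ with $\chi\neq1$.
This proves the first assertion.

For each of the finitely many $\chi\neq1$, choose $p\notin S$ with $\chi_p(p)\neq1$.
If $\Pi\simeq\Pi\otimes\chi$, the eigenvalue $a$ of $T_p$ on $\mathcal H_1(\Pi)$ satisfies $a=\chi_p(p)a$, so $a=0$.
Now \eqref{eq:density} follows from Lemma~\ref{lem:hecke}.
\end{proof}

\subsubsection*{Applications to $p$-spectra}
The Hodge--Laplace operator on $p$-forms is the Casimir operator of the $p$-th exterior power of the cotangent representation of $K$.
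Also, the proofs of (ii) and (iii) used only the conclusion of (i).
We obtain the following.

\begin{corollary}
Let $\Gamma_1,\Gamma_2$ be congruence lattices in $\SL_1(D)$ containing its center.
If $\Gamma_1\ba X$ and $\Gamma_2\ba X$ are isospectral on functions, then for every $p$ their spectra on $p$-forms agree outside a set of eigenvalues of density zero.
Under the hypothesis of Theorem~\ref{thm:division}(iii), the following are equivalent: isospectrality on functions, isospectrality on $p$-forms for all $p$, representation equivalence, and the condition in Theorem~\ref{thm:division}(i).
\end{corollary}

\begin{remark}
For other groups, Theorem~\ref{thm:main}(ii) suggests that the multiplicities can differ only at endoscopic representations.
We do not prove an analogue of \eqref{eq:density} for them.
\end{remark}

\section{The space \texorpdfstring{$\SL_3(\R)/\SO(3)$}{SL(3,R)/SO(3)}}\label{sec:example}

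The lattices of Theorem~\ref{thm:example} will have adelically conjugate levels, so their trace formulas will differ only by a sum over the units of a cyclic cubic field.
These units form a hexagonal lattice in the Cartan subspace.
We arrange that the coefficients of the sum are odd under a reflection of this lattice.
The reflection preserves lengths, but it does not belong to the Weyl group.

Let $L=\Q(\cos(2\pi/7))$, let $\sigma$ generate $\Gal(L/\Q)$, and let $\chi$ be a non-trivial character of $\A^\times/\Q^\times N(\A_L^\times)$.
Let $\omega$ be a primitive cube root of unity.
The group $\Lambda$ of units of $L$ of norm one is a free $\Z[\omega]$-module of rank one, with $\omega$ acting as $\sigma$.
We write its elements as $\ee^v$ with $v\in\Z[\omega]$.
For odd $M$, Kummer theory gives
\begin{equation}\label{eq:kummer}
\Gal\bigl(L(\mu_M,\Lambda^{1/M})/L(\mu_M)\bigr)=\Hom(\Lambda,\mu_M).
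\end{equation}
Indeed, $\Lambda\cap L^{\times M}=\Lambda^M$, and $H^1(L(\mu_M)/L,\mu_M)=0$ because complex conjugation acts on $\mu_M$ by $-1$.

For $l\in\{13,19\}$, fix a ring homomorphism $e_l^+:\Z[\omega]\to\F_l$.
Put $a_l=e_l^+(\omega)$ and $e_l^-(v)=e_l^+(\bar v)$.

\begin{lemma}\label{lem:primes}
For each $l$ and each sign, there are infinitely many primes $p$ with Frobenius $\sigma$ in $L$ that admit a homomorphism $\phi:(\OO_L/p)^\times\to\F_l$ with $\phi(\ee^v)=e_l^\pm(v)$ for all $v$.
\end{lemma}

\begin{proof}
Consider the element $(\sigma,a_l^{\pm1})$ of $\Gal(L(\mu_l)/\Q)=\langle\sigma\rangle\times\F_l^\times$.
It lifts to an element $g$ of order three in $\Gal(L(\mu_l,\Lambda^{1/l})/\Q)$.
Under \eqref{eq:kummer}, $e_l^\pm$ defines an element $g'$ of order $l$ that commutes with $g$.
By Chebotarev's theorem there are infinitely many $p$ with Frobenius $gg'$.
For these, $p\equiv a_l^{\pm1}\pmod l$, and $\ee$ is not an $l$-th power modulo $p\OO_L$, since $(gg')^3=g'^3$ moves $\ee^{1/l}$.
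So there is $\phi$ with $\phi(\ee)=1$.
As $\sigma$ acts on $\OO_L/p$ by the $p$-th power, $\phi(\ee^v)=e_l^\pm(v)$.
\end{proof}

Choose four distinct such primes $p_l^\pm$, with homomorphisms $\phi_l^\pm$.
Let $D$ be the cyclic algebra generated by $L$ and $u$, where
\[
uxu^{-1}=\sigma(x)\quad(x\in L),\qquad u^3=b=\frac{p_{13}^+p_{13}^-}{p_{19}^+p_{19}^-}.
\]
Put $\eta_{13}=1$ and $\eta_{19}=-1$.
There is a primitive cube root of unity $\zeta$ such that $\chi_p(b)=\zeta^{\eta_l}$ for $p=p_l^\pm$.
At every other place $\chi_p(b)=1$; for $p=7$ this follows from the product formula.
So $D$ is a division algebra ramified exactly at the four primes, and $\HH=\SL_1(D)$ has $\HH(\R)=\SL_3(\R)$.
The group $\HH(\Q)$ is torsion-free, since a cubic field contains no roots of unity other than $\pm1$, and $\nrd(-1)=-1$.

\subsubsection*{The levels}
For $\gamma\in L^\times\smallsetminus\Q^\times$ with conjugates $\gamma_i$, put $\mathfrak d(\gamma)=\prod_{i\neq j}(1-\gamma_i/\gamma_j)$.
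Given a compact open subgroup $U_p\subset\HH(\Q_p)$ and $v\neq0$, put
\begin{equation}\label{eq:orbital}
I_p(v)=|\mathfrak d(\ee^v)|_p^{1/2}\int_{D_p^\times/L_p^\times}\chi_p(\nrd x)\,1_{U_p}(x\ee^vx^{-1})\,dx.
\end{equation}
We use two known facts, the fundamental lemma and the transfer for $\SL_3$ \cite{Ko81,LS89,HH95}.
The transfer factor reduces to $|\mathfrak d|_p^{1/2}$ here, because $\prod_{i<j}(\gamma_i-\gamma_j)$ is a norm from $L$.
\begin{enumerate}
\item[(T1)] Suppose $p\neq7$, $D_p=M_3(\Q_p)$, $\OO_{L,p}\subset M_3(\Z_p)$ and $U_p=\SL_3(\Z_p)$.
Then $I_p(v)=1$ for the standard measures.
\item[(T2)] For any $U_7$, the function $\ee^v\mapsto I_7(v)$ is the restriction of a locally constant function on the norm one group $L_7^1$.
\end{enumerate}
We now choose the level at $7$, at an auxiliary prime $q$, and at the four ramified primes.

\begin{lemma}\label{lem:seven}
There are a group $U_7$ and an integer $M$, with no prime factors other than $3$ and $7$, such that $I_7$ is real, $I_7(1)>0$, $I_7(\omega v)=I_7(v)$, and $I_7(v)$ depends only on $v$ modulo $M$.
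\end{lemma}

\begin{proof}
Identify $D_7$ with $\operatorname{End}_{\Q_7}(L_7)$, and let $x^*$ be the adjoint of $x$ for the trace form.
Let $\mathfrak p$ be the maximal ideal of $L_7$.
For $k\geq1$, let $V_k$ be the group of $g\in\HH(\Q_7)$ such that $(g-1)\mathfrak p^j\subset\mathfrak p^{j+k}$ for all $j$.
It is normalized by $L_7^\times$ and stable under $*$.
We take $U_7=L_7^1V_k$.

The substitution $x\mapsto(x^*)^{-1}$ in \eqref{eq:orbital} replaces $\chi$ by $\bar\chi$, so $I_7$ is real.
The element $\sigma\in\operatorname{End}(L_7)$ has determinant one, so $I_7(\omega v)=I_7(v)$.

The sets $\{x\in D_7^\times/L_7^\times:x\ee x^{-1}\in L_7^1V_k\}$ are compact and open, and they decrease to $\{1,\sigma,\sigma^2\}$.
For large $k$ we therefore have $\chi_7(\nrd x)=1$ on such a set, and $I_7(1)>0$.
Finally, $M$ exists by (T2), since $L_7^1$ is the product of $\mu_3$ and a pro-$7$ group.
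\end{proof}

By \eqref{eq:kummer} and Chebotarev's theorem, there are a prime $q$, completely split in $L(\mu_M)$, and a prime $\mathfrak q$ of $L$ over it, such that
\[
\ee^v\text{ is an $M$-th power modulo }\mathfrak q\iff v\in\Z+M\Z[\omega].
\]
Identify $D_q$ with $M_3(\Q_q)$ so that $L_q$ is diagonal.
Let $U_q$ be the group of $g\in\SL_3(\Z_q)$ whose reduction has the first basis vector as an eigenvector, with eigenvalue an $M$-th power.

\begin{lemma}\label{lem:q}
$I_q(v)$ is a fixed positive multiple of $\#\{i\in\Z/3:\omega^iv\in\Z+M\Z[\omega]\}$.
\end{lemma}

\begin{proof}
The character $\chi_q$ is trivial.
We use the Iwasawa decomposition.
Up to a constant, $I_q(v)$ is the average, over upper unipotent $n\in\SL_3(\F_q)$, of the number of eigenlines of $\ee^vn$ in $\F_q^3$ whose eigenvalue is an $M$-th power.
There are $q^{i-1}$ lines whose last non-zero coordinate is the $i$-th.
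Each is an eigenline for a proportion $q^{1-i}$ of the $n$, and the eigenvalue is then the $i$-th diagonal entry of $\ee^v$.
These entries are the Galois conjugates of $\ee^v$ modulo $\mathfrak q$.
\end{proof}

For $p=p_l^\pm$, the maximal order $\OO_p$ of $D_p$ has residue field $\OO_L/p$.
So $\phi_l^\pm$ defines a homomorphism on $\HH(\Q_p)\subset\OO_p^\times$.
For $m\in\Z/3$ put
\[
U_l^{(m)}=\bigl\{(g^+,g^-)\in\HH(\Q_{p_l^+})\times\HH(\Q_{p_l^-}):a_l^m\phi_l^+(g^+)=\phi_l^-(g^-)\bigr\}.
\]
These three groups are conjugate under powers of $u\in D_{p_l^+}^\times$.
Define
\[
B_l(v)=\sum_{i\in\Z/3\,:\ e_l^+(\omega^iv)=e_l^+(\bar v)}\zeta^{\eta_li}.
\]
Directly from the definition,
\begin{equation}\label{eq:B}
B_l(1)=1,\qquad B_l(\bar v)=\overline{B_l(v)},\qquad B_l(\omega v)=\zeta^{\eta_l}B_l(v).
\end{equation}

\begin{lemma}\label{lem:block}
The analogue of \eqref{eq:orbital} for the pair of primes $p_l^\pm$ and the group $U_l^{(m)}$ is a fixed positive multiple of $\zeta^{-\eta_lm}B_l(v)$.
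\end{lemma}

\begin{proof}
For $p=p_l^\pm$, the space $D_p^\times/L_p^\times$ is the union of the images of $\OO_p^\times u^j$, $j\in\Z/3$, which are disjoint and have equal measure.
On the $j$-th of them, $\chi_p(\nrd x)=\zeta^{\eta_lj}$ and $\phi_l^\pm(x\ee^vx^{-1})=e_l^\pm(\omega^jv)$.
So the integral is proportional to the sum of $\zeta^{\eta_l(j+k)}$ over the pairs $(j,k)$ with $e_l^+(\omega^{m+j+k}v)=e_l^+(\bar v)$.
This sum is $3\zeta^{-\eta_lm}B_l(v)$.

If $B_l(v)\neq0$, then both $e_l^\pm(v)$ are non-zero.
Since $l\nmid p-1$, the residue of $\ee^v$ then lies outside $\F_p$, and $|\mathfrak d(\ee^v)|_p=1$ at both primes.
\end{proof}

Let $U^{(m)}$ be the product of $U_{13}^{(m)}$, $U_{19}^{(0)}$, $U_7$, $U_q$ and, at all other primes, the norm one groups of a fixed maximal order containing $\OO_L$.
Put $\Gamma_m=\HH(\Q)\cap U^{(m)}$ and
\[
I(v)=I_7(v)\,I_q(v)\,B_{13}(v)\,B_{19}(v).
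\]

\begin{lemma}\label{lem:odd}
One has $I(\omega v)=I(v)$ and $I(\bar v)=\overline{I(v)}$, and $\operatorname{Im}I$ is not identically zero.
\end{lemma}

\begin{proof}
The first identity follows from Lemmas~\ref{lem:seven} and~\ref{lem:q} and from \eqref{eq:B}.
Next, $I_q(\bar v)=I_q(v)$.
If this number is non-zero, then $\bar v\equiv\omega^jv\pmod M$ for some $j$, so $I_7(\bar v)=I_7(v)$.
With \eqref{eq:B}, this gives the second identity.
If $v\equiv1\pmod{13M}$ and $v\equiv\omega\pmod{19}$, then $I(v)$ is a positive multiple of $\zeta^{-1}$.
\end{proof}

\subsubsection*{Comparison of traces}
Let $R_m$ be the representation of $G$ on $L^2(\Gamma_m\ba G)$.
For $h$ in Harish-Chandra's $L^1$-Schwartz space, let $\Psi_h(\ee^v)$ be the orbital integral of $h$ at $\ee^v$, multiplied by $|\mathfrak d(\ee^v)|^{1/2}$.
The next computation follows the method of \cite{LL79}.

\begin{proposition}\label{prop:trace}
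There is a constant $\kappa\neq0$ such that, for all $h$,
\[
\tr R_1(h)-\tr R_2(h)=\kappa\sum_{v\neq0}\operatorname{Im}I(v)\,\Psi_h(\ee^v).
\]
\end{proposition}

\begin{proof}
Put $f_m=h\otimes1_{U^{(m)}}/\vol U^{(m)}$.
By strong approximation, $\tr R_m(h)$ is the trace of $f_m$ on $L^2(\HH(\Q)\ba\HH(\A))$.
It is thus a weighted sum of adelic orbital integrals.
The identity contributes the same for all $m$.

Any other $\gamma\in\HH(\Q)$ generates a cubic field $L_\gamma$.
The $\HH(\Q)$-classes in the $D^\times$-class of $\gamma$ are those of $y\gamma y^{-1}$, where $\nrd y$ runs through $\Q^\times/N(L_\gamma^\times)$.
The $\HH(\A)$-orbit of $y\gamma y^{-1}$ is the open subset of $D_\A^\times/\A_{L_\gamma}^\times$ on which $\nrd x\in\nrd(y)N(\A_{L_\gamma}^\times)$.
So these classes together contribute a positive constant, depending only on $L_\gamma$, times
\[
\sum_{\chi'}\int_{D_\A^\times/\A_{L_\gamma}^\times}\chi'(\nrd x)\,f_m(x\gamma x^{-1})\,dx.
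\]
Here $\chi'$ runs through the characters of $\A^\times/\Q^\times N(\A_{L_\gamma}^\times)$.
This group has order three if $L_\gamma$ is cyclic, and is trivial otherwise.

The terms with $\chi'=1$ do not depend on $m$, because the groups $U^{(m)}$ are conjugate in $D_{\A_f}^\times$.
A term with $\chi'\neq1$ vanishes unless $\chi'\circ\nrd$ is trivial on the normalizer of $U^{(m)}$.
For every $p\neq7$, the reduced norms of this normalizer include $\Z_p^\times$.
So $\chi'$ must be unramified outside $7$, which means that $\chi'=\chi^{\pm1}$ and $L_\gamma\simeq L$.

Since $U^{(m)}$ is compact, only units contribute, and we may take $\gamma=\ee^v$.
We apply the product formula to $\mathfrak d(\ee^v)$, together with (T1) and Lemma~\ref{lem:block}.
The remaining terms then add up to a fixed positive multiple of $\sum_{v\neq0}\operatorname{Re}(\zeta^{-m}I(v))\Psi_h(\ee^v)$.
Finally, $\operatorname{Re}((\zeta^{-1}-\zeta^{-2})I(v))=\pm\sqrt3\operatorname{Im}I(v)$.
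\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Identify $L\otimes\R$ with the diagonal matrices, and let $\mathfrak a$ be the space of those of trace zero.
Write $\ee^v=k_v\exp(y_v)$, with $k_v\in\SO(3)$ diagonal and $y_v\in\mathfrak a$.
The map $v\mapsto y_v$ is additive and turns multiplication by $\omega$ into a rotation of order three.
So $|y_v|$ is proportional to $|v|$.
The $v$ with $k_v=1$ form an ideal containing $2$, which is therefore $(1)$ or $(2)$.
For all other $v$, $k_v$ is a rotation by the angle $\pi$.
Hence, for $\tau\in\widehat K$, the number $\tr\tau(k_v)$ is non-zero, and it is unchanged by $v\mapsto\bar v$ and by $v\mapsto\omega v$.

Let $z$ be in the center of the enveloping algebra of $G$, and let $h$ be the pointwise trace of the kernel of $ze^{-t\Delta_\tau}$.
By \cite[\S2]{BM83}, $h$ is in the $L^1$-Schwartz space and $\tr\pi(h)=[\tau:\pi]\,\pi(z)\,e^{-t\lambda(\pi)}$.
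On the principal series with parameters $(\delta,\nu)$ this equals
\[
[\tau:\delta]\,P(\nu)\,e^{-t(|\nu|^2+|\rho|^2)},
\]
where $P$ is the $W$-invariant polynomial attached to $z$.
The characters of the principal series are the Fourier transforms of the normalized orbital integrals on the diagonal subgroup \cite[Ch.~X]{Kn}.
Fourier inversion and Proposition~\ref{prop:trace} give
\begin{equation}\label{eq:final}
\tr R_1(h)-\tr R_2(h)=\sum_{v\neq0}\operatorname{Im}I(v)\,\tr\tau(k_v)\,Q(y_v)\,e^{-|y_v|^2/4t},
\end{equation}
where $Q$ is a $W$-invariant polynomial on $\mathfrak a$.
For $z=1$ it is constant.
For fixed $t$, every $W$-invariant polynomial $Q$ arises from some $z$.

Take $z=1$.
By Lemma~\ref{lem:odd}, the terms for $v$ and $\bar v$ in \eqref{eq:final} cancel.
So the heat traces of $\Delta_{\tau,\Gamma_1}$ and $\Delta_{\tau,\Gamma_2}$ agree, and the manifolds are $\tau$-isospectral.

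Suppose that $\Gamma_1$ and $\Gamma_2$ were $\tau$-representation equivalent.
Then the right-hand side of \eqref{eq:final} would vanish for all $Q$ and $t$.
Letting $t\to0$ isolates the shortest $v$ with $\operatorname{Im}I(v)\neq0$.
Invariant polynomials separate $W$-orbits.
So, for such a $v$, the sum of $\operatorname{Im}I(v')\tr\tau(k_{v'})$ over the $v'$ with $y_{v'}\in Wy_v$ would vanish.

If $y_{v'}\in Wy_v$, comparing first coordinates gives $\ee^{v'}=\pm\sigma^j(\ee^v)$ for some $j$, and the sign is $+$ by taking norms.
Thus $v'\in\{v,\omega v,\omega^2v\}$, and the sum equals $3\operatorname{Im}I(v)\tr\tau(k_v)\neq0$.
This contradiction proves the theorem.
\end{proof}

\begin{remark}
The counterexample on $S^{4n-1}$ in \cite{LM21} consists of two isometric manifolds, whose groups differ by an outer automorphism.
That does not happen here.
The outer automorphism of $\SL_3(\R)$ takes each $\pi$ to its contragredient, so it does not change the numbers $n_\Gamma(\pi)$.
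In particular, the two manifolds are not isometric.
They are isospectral on $p$-forms for every $p$, but the algebra of invariant differential operators on functions has different joint spectra on them.
\end{remark}

\begin{thebibliography}{BMS24}

\bibitem[Ax71]{Ax71}
{\sc J. Ax}. {\it On Schanuel's conjectures}. Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[BM83]{BM83}
{\sc D. Barbasch, H. Moscovici}. {\it $L^2$-index and the Selberg trace formula}. J. Funct. Anal. \textbf{53} (1983), 151--201.

\bibitem[BP24]{BP24}
{\sc A. Bartel, A. Page}. {\it Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}. arXiv:2407.07240.

\bibitem[BMS24]{BMS24}
{\sc C. Bhagwat, K. Mondal, G. Sachdeva}. {\it On infinitesimal $\tau$-isospectrality of locally symmetric spaces}. arXiv:2405.09847.

\bibitem[BPR14]{BPR14}
{\sc C. Bhagwat, S. Pisolkar, C.S. Rajan}. {\it Commensurability and representation equivalent arithmetic lattices}. Int. Math. Res. Not. IMRN (2014). arXiv:1207.3891.

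\bibitem[BR11]{BR11}
{\sc C. Bhagwat, C.S. Rajan}. {\it On a spectral analog of the strong multiplicity one theorem}. Int. Math. Res. Not. IMRN \textbf{2011}:18 (2011), 4059--4073.

\bibitem[Bi]{Bi}
{\sc J.-M. Bismut}. Hypoelliptic Laplacian and orbital integrals. {\it Ann. of Math. Stud.} \textbf{177}. Princeton Univ. Press, 2011.

\bibitem[Ch]{Ch}
{\sc I. Chavel}. Eigenvalues in Riemannian geometry. Academic Press, 1984.

\bibitem[DG89]{DG89}
{\sc D. DeTurck, C. Gordon}. {\it Isospectral deformations II: Trace formulas, metrics, and potentials}. Comm. Pure Appl. Math. \textbf{42} (1989), 1067--1095.

\bibitem[DR11]{DR11}
{\sc P.G. Doyle, J.P. Rossetti}. {\it Laplace-isospectral hyperbolic 2-orbifolds are representation-equivalent}. arXiv:1103.4372.

\bibitem[HC]{HC}
{\sc Harish-Chandra}. Admissible invariant distributions on reductive $p$-adic groups. {\it Univ. Lecture Ser.} \textbf{16}. Amer. Math. Soc., 1999.

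\bibitem[HH95]{HH95}
{\sc G. Henniart, R. Herb}. {\it Automorphic induction for $GL(n)$ (over local nonarchimedean fields)}. Duke Math. J. \textbf{78} (1995), 131--192.

\bibitem[JKZ13]{JKZ13}
{\sc F. Jouve, E. Kowalski, D. Zywina}. {\it Splitting fields of characteristic polynomials of random elements in arithmetic groups}. Israel J. Math. \textbf{193} (2013), 263--307.

\bibitem[KM26]{KM26}
{\sc J. Katz, D.B. McReynolds}. {\it Isospectral congruence manifolds, spectral rigidity, and a converse to Vign\'eras}. arXiv:2610.39874.

\bibitem[Kn]{Kn}
{\sc A.W. Knapp}. Representation theory of semisimple groups. Princeton Univ. Press, 1986.

\bibitem[Ko81]{Ko81}
{\sc R. Kottwitz}. {\it Unstable orbital integrals on $SL(3)$}. Duke Math. J. \textbf{48} (1981), 649--664.

\bibitem[LL79]{LL79}
{\sc J.-P. Labesse, R.P. Langlands}. {\it $L$-indistinguishability for $SL(2)$}. Canad. J. Math. \textbf{31} (1979), 726--785.

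\bibitem[LS89]{LS89}
{\sc R.P. Langlands, D. Shelstad}. {\it Orbital integrals on forms of $SL(3)$, II}. Canad. J. Math. \textbf{41} (1989), 480--507.

\bibitem[LM21]{LM21}
{\sc E.A. Lauret, R.J. Miatello}. {\it Strong representation equivalence for compact symmetric spaces of real rank one}. Pacific J. Math. \textbf{314} (2021). arXiv:1812.09606.

\bibitem[Ma71]{Ma71}
{\sc I.G. Macdonald}. Spherical functions on a group of $p$-adic type. Ramanujan Institute, Madras, 1971.

\bibitem[Mc14]{Mc14}
{\sc D.B. McReynolds}. {\it Isospectral locally symmetric manifolds}. Indiana Univ. Math. J. \textbf{63} (2014), 533--549.

\bibitem[Pe96]{Pe96}
{\sc H. Pesce}. {\it Repr\'esentations relativement \'equivalentes et vari\'et\'es riemanniennes isospectrales}. Comment. Math. Helv. \textbf{71} (1996), 243--268.

\bibitem[Pi09]{Pi09}
{\sc J. Pila}. {\it On the algebraic points of a definable set}. Selecta Math. (N.S.) \textbf{15} (2009), 151--170.

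\bibitem[PW06]{PW06}
{\sc J. Pila, A.J. Wilkie}. {\it The rational points of a definable set}. Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem[PZ08]{PZ08}
{\sc J. Pila, U. Zannier}. {\it Rational points in periodic analytic sets and the Manin--Mumford conjecture}. Rend. Lincei Mat. Appl. \textbf{19} (2008), 149--162.

\bibitem[PlR]{PlR}
{\sc V. Platonov, A. Rapinchuk}. Algebraic groups and number theory. Academic Press, 1994.

\bibitem[PR09]{PR09}
{\sc G. Prasad, A.S. Rapinchuk}. {\it Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}. Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 113--184.

\bibitem[PS26]{PS26}
{\sc S. Pujahari, P.P. Satpathy}. {\it Near isospectrality and spectral rigidity for compact locally symmetric manifolds}. arXiv:2606.09320.

\bibitem[Ra07]{Ra07}
{\sc C.S. Rajan}. {\it On isospectral arithmetical spaces}. Amer. J. Math. \textbf{129} (2007), 791--806.

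\bibitem[Ra10]{Ra10}
{\sc C.S. Rajan}. {\it Some questions on spectrum and arithmetic of locally symmetric spaces}. Adv. Stud. Pure Math. \textbf{58} (2010), 137--157.

\bibitem[Sa87]{Sa87}
{\sc P. Sarnak}. {\it Statistical properties of eigenvalues of the Hecke operators}. In: Analytic number theory and Diophantine problems, {\it Progr. Math.} \textbf{70}, Birkh\"auser, 1987, 321--331.

\bibitem[Sp89]{Sp89}
{\sc R.J. Spatzier}. {\it On isospectral locally symmetric spaces and a theorem of von Neumann}. Duke Math. J. \textbf{59} (1989), 289--294.

\bibitem[Su85]{Su85}
{\sc T. Sunada}. {\it Riemannian coverings and isospectral manifolds}. Ann. of Math. (2) \textbf{121} (1985), 169--186.

\bibitem[Vi80]{Vi80}
{\sc M.-F. Vign\'eras}. {\it Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}. Ann. of Math. (2) \textbf{112} (1980), 21--32.

\bibitem[Wi96]{Wi96}
{\sc A.J. Wilkie}. {\it Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}. J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

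\end{thebibliography}

\end{document}
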